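\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bE{\mathbb E}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\SM{S_{\rm M}}
\def\1{\mathbf 1}
\def\eps{\varepsilon}

\begin{document}

\title[Chains with Logarithmic Surface Energy]
{Equilibrium states of quantum spin chains \\ with logarithmic surface energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Araki and Kishimoto, a quantum spin chain with bounded surface
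energy has a unique KMS state. We determine how fast the surface energy must
grow for uniqueness to fail. If the surface energy of $n$ sites, multiplied by
the inverse temperature, is eventually at most $c\log n$ with $c<1$, then the
translation-invariant equilibrium state is unique. The constant $1$ is optimal.
For a space of interactions containing all pair interactions of order $r^{-2}$,
we obtain uniqueness among all KMS states as part of a dichotomy: the energy
needed to exchange two KMS states on $n$ sites either stays bounded or reaches
$(4-o(1))\log n$. It follows that uniqueness is an open condition. Thus the
discontinuity of the phase transition predicted by Thouless holds for arbitrary
non-commuting interactions in this space. We also give the optimal bound on the
jump for inverse square interactions and an application to gauge-invariant
$C^*$-systems.
\end{abstract}

\maketitle

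\section*{Introduction}

Thermal equilibrium of a quantum spin system can be defined by the KMS
condition, by the Gibbs condition or by the variational principle, and the
three definitions agree on translation-invariant states (see \cite{BR}). In one
dimension the basic fact about these states is the theorem of Araki \cite{Ar}
and Kishimoto \cite{Ki}: if the surface energy $W_n$ of an interval of length
$n$ is bounded in $n$, then there is only one KMS state. Much of the
one-dimensional theory rests on it. For instance, Akiho, Hiai and Petz
\cite{AHP} use it to identify the three kinds of equilibrium states in
gauge-invariant $C^*$-systems, and they stress in \cite[\S5.4]{AHP} that their
proof depends on it. Later work on long-range quantum chains has dealt with the
decay of correlations \cite{PP,KK} and with zeros of the partition function
\cite{LR}. As far as we know, the condition for uniqueness has not been
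weakened.

The energy-entropy argument of Landau and Thouless \cite{Th} predicts the right
condition. A droplet of one phase inside another costs only surface energy,
while on the scale $n$ the positions of its two ends carry entropy $2\log n$.
So phases should coexist only if $W_n$ grows at least logarithmically, and if
the growth is just logarithmic, then two coexisting phases should never be
close. Simon and Sokal \cite{SS} made the argument rigorous under additional
assumptions. For the Ising ferromagnet with coupling $Jr^{-2}$, Fr\"ohlich and
Spencer \cite{FS} established the phase transition, and Aizenman, Chayes,
Chayes and Newman \cite{ACCN} proved that the spontaneous magnetization $m$
either vanishes or satisfies $2\beta Jm^2\ge1$ (see also \cite{IN,DGT}). For
general classical chains, Berbee \cite{Be} gave a uniqueness criterion which
reaches the logarithmic scale, and Pavlov \cite{Pa} proved uniqueness of the
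invariant equilibrium state under an $o(\log n)$ condition. The sharp classical
results use random-cluster representations or conditional probabilities. A
general non-commuting interaction has neither.

The first aim of this paper is to prove the prediction for quantum chains with
the optimal constant. With the inverse temperature absorbed in the interaction,
the condition is $\limsup_n\|W_n\|/\log n<1$. Theorem \ref{T-1.1} treats
translation-invariant states for all summable interactions. Theorem \ref{T-1.2}
treats all KMS states for a space of many-body interactions which contains the
pair interactions of order $r^{-2}$. The second aim is the Thouless effect. In
the same space we show that uniqueness of the KMS state is an open condition,
so that phases coexist at the critical temperature itself. No symmetry,
positivity or correlation inequality is assumed. In Section 5 we deduce the
quantum form of the inequality $2\beta Jm^2\ge1$ and carry the equivalence of
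\cite{AHP} over to unbounded surface energies.

Three ingredients are borrowed. Locating a phase boundary by an ergodic
theorem, as in Section 2, is the idea of \cite{Pa}. Exchanging two independent
copies of a system on a region is familiar from classical uniqueness proofs
\cite{vdB}. The last step, from bounded relative entropy to uniqueness, is
Araki's \cite{Ar}. The main new argument is in Sections 3 and 4, where a
qualitative statement about invariant states is turned into a power law valid
for all KMS states.

\section{Surface energies and exchange energies}

Let $\cF:=\bigotimes_\bZ M_d(\bC)$, let $\cF_X$ be the subalgebra belonging to
$X\subset\bZ$, and let $\theta$ be the shift. The restriction of a state
$\omega$ to $\cF_X$ is written $\omega_X$. A subscript $n$ stands for the
interval $[1,n]$. We write $S(\omega_X)$ for the von Neumann entropy and
$S(\psi,\omega)$ for the relative entropy, which is
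$\Tr\psi(\log\psi-\log\omega)$ for density matrices. Their standard properties
are found in \cite{OP}.

By an {\it interaction} we always mean a family of selfadjoint
$\Phi(X)\in\cF_X$, indexed by the nonempty finite $X\subset\bZ$, such that
$$
\theta(\Phi(X))=\Phi(X+1)\quad\mbox{and}\quad\sum_{X\ni0}\|\Phi(X)\|<\infty.
$$
The inverse temperature is absorbed in $\Phi$. We say that $X$ {\it crosses}
$\Lambda$ if it meets both $\Lambda$ and $\Lambda^c$. For finite $\Lambda$ the
{\it local Hamiltonian} and the {\it surface energy} are
$$
H_\Lambda:=\sum_{X\subset\Lambda}\Phi(X),\qquad
W_\Lambda:=\sum_{X\text{ crosses }\Lambda}\Phi(X),
$$
and we put
$$
\tau(\Phi):=\limsup_{n\to\infty}\frac{\|W_n\|}{\log n}.
$$
Let $P(\Phi):=\lim_n\frac1n\log\Tr e^{-H_n}$ be the pressure,
$s(\omega):=\lim_n\frac1nS(\omega_n)$ the mean entropy, and
$A_\Phi:=\sum_{X\ni0}\Phi(X)/|X|$. An {\it equilibrium state} is a
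$\theta$-invariant state with $P(\Phi)=s(\omega)-\omega(A_\Phi)$. The
equilibrium states form a nonempty compact convex set whose extreme points are
ergodic \cite{BR,Is}.

Given two states $\omega,\omega'$ and a finite interval $I$, we can exchange
their parts inside $I$. The resulting change of the total energy is the
{\it exchange energy}
\begin{equation}\label{F-1.1}
E_I(\omega,\omega'):=
\bigl(\omega'_I\otimes\omega_{I^c}+\omega_I\otimes\omega'_{I^c}
-\omega-\omega'\bigr)(W_I)\ \le\ 4\|W_I\|.
\end{equation}

\begin{thm}\label{T-1.1}
If $\omega$ and $\omega'$ are distinct ergodic equilibrium states of an
interaction $\Phi$, then
$$
\limsup_{n\to\infty}\frac{E_n(\omega,\omega')}{\log n}\ge4.
$$
In particular, $\Phi$ has a unique equilibrium state if $\tau(\Phi)<1$.
\end{thm}

To discuss KMS states we fix $\lambda>0$ and let $\cL_\lambda$ be the Banach
space of interactions with
$$
\|\Phi\|_\lambda:=\sup_{n\ge1}\frac1{1+\log n}
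\sum_{X\ni0}e^{\lambda|X|}\min\{n,1+\diam X\}\,\|\Phi(X)\|<\infty.
$$
It contains all interactions of finite range and all pair interactions with
$\|\Phi(\{0,r\})\|=O(r^{-2})$. Each $\Phi\in\cL_\lambda$ defines a
one-parameter automorphism group $\alpha$ of $\cF$, whose generator is
$\delta(a)=i\sum_X[\Phi(X),a]$ on local elements \cite[6.2.4]{BR}. A state
$\omega$ is a {\it KMS state} of $\Phi$ if every function
$t\mapsto\omega(a\alpha_t(b))$ has a bounded continuous extension to
$0\le\operatorname{Im}z\le1$ which is analytic inside and equals
$\omega(\alpha_t(b)a)$ at $t+i$. We use the following known facts.
\begin{itemize}
\item[(K1)] The KMS states form a simplex. Its extreme points are the KMS
states which are factor states, and they are mutually disjoint. Every KMS state
is the barycenter of a unique probability measure on the extreme points
\cite[5.3.30]{BR}.
\item[(K2)] The $\theta$-invariant KMS states are exactly the equilibrium
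states \cite[6.2.42]{BR}.
\item[(K3)] Let $\omega$ be a KMS state and $V$ an absolutely convergent sum of
some of the terms $\Phi(X)$. Then the perturbed state $[\omega^{-V}]$ is a KMS
state for the dynamics with these terms deleted \cite[5.4.4]{BR}, and
$S(\psi,[\omega^{-V}])\le S(\psi,\omega)+2\|V\|$ for every state $\psi$
\cite[(1.3)]{AHP}.
\end{itemize}

The next theorem is our main result.

\begin{thm}\label{T-1.2}
Let $\Phi\in\cL_\lambda$, and let $E_n(\Phi)$ be the supremum of
$E_n(\omega,\omega')$ over all KMS states $\omega,\omega'$ of $\Phi$. Then the
following are equivalent:
\begin{itemize}
\item[(i)] $\Phi$ has a unique KMS state;
\item[(ii)] $\Phi$ has a unique equilibrium state, and it is a factor state;
\item[(iii)] $\sup_nE_n(\Phi)<\infty$;
\item[(iv)] $\limsup_nE_n(\Phi)/\log n<4$.
\end{itemize}
The interactions satisfying these conditions form an open subset of
$\cL_\lambda$, which contains every $\Phi\in\cL_\lambda$ with $\tau(\Phi)<1$.
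\end{thm}

Consequently the set of $\beta\ge0$ for which $\beta\Phi$ has several KMS
states is closed. If it is not empty, then it has a least element $\beta_c>0$,
and phases already coexist at $\beta_c$. A pair interaction with
$\limsup_rr^2\|\Phi(\{0,r\})\|<1/2$ has a unique KMS state, whatever finite
range terms are added to it. Pair interactions of order $o(r^{-2})$ therefore
have a unique KMS state at every temperature.

\begin{remark}\label{R-1.3}
The constants $1$ and $4$ are optimal in both theorems. The Ising interaction
$\Phi(\{x,x+r\})=-J_r\sigma^3_x\sigma^3_{x+r}$ with $J_r=Jr^{-2}$ for $r\ge2$
has $\tau(\Phi)=2J$. For every $J>1/2$ it has a spontaneous magnetization if
$J_1$ is large enough \cite{IN} (see also \cite{DGT}). So uniqueness fails for
values of $\tau(\Phi)$ arbitrarily close to $1$, and by \eqref{F-1.1} the
constant $4$ cannot be increased either.
\end{remark}

We end this section by preparing the {\it doubled chain} $\cF\otimes\cF$. It is
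a spin chain with the interaction
$$
\Psi(X):=\Phi(X)\otimes\1+\1\otimes\Phi(X),
$$
and we keep the letters $\theta,\alpha,\delta$ for its shift, dynamics and
generator. If $\omega,\omega'$ are KMS states of $\Phi\in\cL_\lambda$, then
$\chi:=\omega\otimes\omega'$ is a KMS state of $\Psi$. For finite $Y$ let $u_Y$
be the selfadjoint unitary which interchanges the two copies at every site of
$Y$. It commutes with $\Psi(X)$ unless $X$ crosses $Y$. Hence, with
$$
Q_I:=\sum_{X\text{ crosses }I}\bigl(\Psi(X)-u_I\Psi(X)u_I\bigr),
$$
we have
\begin{equation}\label{F-1.2}
\delta(u_I)=iQ_Iu_I,\qquad\chi(u_IQ_Iu_I)=E_I(\omega,\omega').
\end{equation}

The first lemma is a form of Robinson's estimate \cite[6.2.4]{BR}.

\begin{lemma}\label{L-1.4}
Let $\|\Phi\|_\lambda\le M$ and $\vartheta:=\lambda/(16M)$. If
$a\in\cF\otimes\cF$ is supported in a finite set $X$, then $\alpha_t(a)$
extends analytically to $|\operatorname{Im}z|<2\vartheta$. For
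$|z|\le\vartheta$ one can write $\alpha_z(a)=\sum_Za_Z$, with $a_Z$ supported
in the finite set $Z$ and
$$
\sum_Ze^{\lambda|Z|/2}\|a_Z\|\le2e^{\lambda|X|}\|a\|.
$$
\end{lemma}

\begin{proof}
Let $N_\mu(b)$ be the infimum of $\sum_Ze^{\mu|Z|}\|b_Z\|$ over all such
decompositions of $b$. The commutator $[\Psi(Y),b_Z]$ is supported in
$Y\cup Z$ and vanishes unless $Y$ meets $Z$. Since
$|Z|e^{-t|Z|}\le1/(et)$, we get
$$
N_{\mu-t}(\delta(b))\le\frac{4M}{et}N_\mu(b),\qquad0<t\le\mu\le\lambda.
$$
Taking $m$ steps with $t=\lambda/(2m)$ gives
$N_{\lambda/2}(\delta^m(a))\le m!\,(8M/\lambda)^me^{\lambda|X|}\|a\|$. Now sum
the Taylor series of $\alpha_z(a)$ and apply $\alpha_t$ for real $t$.
\end{proof}

For an invertible $b$ we write $\chi^b:=\chi(b^*\cdot\,b)/\chi(b^*b)$.

\begin{lemma}\label{L-1.5}
If $\chi$ is a KMS state and $b$ is an invertible element in the domain of
$\delta$, then
$$
S(\chi^b,\chi)\le\frac{-i\chi(b^*\delta(b))}{\chi(b^*b)}
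+\log\frac{\|b\|^2}{\chi(b^*b)}.
$$
\end{lemma}

\begin{proof}
We may assume $\chi(b^*b)=1$. Let $\cM$ and $\Omega$ be the von Neumann algebra
and the vector of the GNS representation of $\chi$. The modular operator is
$\Delta=e^{-L}$, where $e^{itL}x\Omega=\alpha_t(x)\Omega$. The vector
$v:=b\Omega$ is cyclic and separating, and by definition
$S(\chi^b,\chi)=-\langle v,(\log\Delta')v\rangle$. Here $\Delta'$ is the
relative modular operator: $\cM v$ is a core for $\Delta'^{1/2}$ and
$\|\Delta'^{1/2}xv\|=\|x^*\Omega\|$. For $x\in\cM$ we have
$$
\|\Delta^{1/2}xv\|=\|b^*x^*\Omega\|\le\|b\|\,\|\Delta'^{1/2}xv\|,
$$
so $\Delta\le\|b\|^2\Delta'$. The operator monotonicity of the logarithm gives
$S(\chi^b,\chi)\le\langle v,Lv\rangle+\log\|b\|^2$, and
$Lv=-i\delta(b)\Omega$.
\end{proof}

Take $b=u_I$ and $\chi=\omega\otimes\omega'$. By \eqref{F-1.2} and the
superadditivity of relative entropy with respect to a product state, any two
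KMS states satisfy
\begin{equation}\label{F-1.3}
S(\omega'_I\otimes\omega_{I^c},\omega)+S(\omega_I\otimes\omega'_{I^c},\omega')
\le S(\chi^{u_I},\chi)\le E_I(\omega,\omega').
\end{equation}

\section{The entropy of a droplet}

In this section we prove Theorem \ref{T-1.1} and the implication
(iv) $\Rightarrow$ (ii) of Theorem \ref{T-1.2}.

Fix a finite family $(p_s)_{s\in\Sigma}$ of positive definite matrices which
span $M_d(\bC)$ and sum to $\1$. Measuring this family at every site in a state
$\omega$ yields a random sequence $\zeta\in\Sigma^\bZ$ of {\it outcomes}. Its
law $\mu_\omega$ is given by
$\mu_\omega(\zeta_X)=\omega\bigl(\bigotimes_{x\in X}p_{\zeta_x}\bigr)$ for
finite $X$. There is a constant $C_0\ge2$ such that, for all states
$\omega,\psi$,
\begin{equation}\label{F-2.1}
\mu_\omega(\zeta_X)\ge C_0^{-|X|},\qquad
\|\omega_X-\psi_X\|\le C_0^{|X|}
\sum_{\zeta_X}|\mu_\omega(\zeta_X)-\mu_\psi(\zeta_X)|.
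\end{equation}
For the second inequality, choose matrices $q_s$ with $a=\sum_s\Tr(aq_s)p_s$
for all $a\in M_d(\bC)$ and take tensor products.

By a {\it droplet of size $n$} we mean a random interval $I=(a,b]$, where the
integers $a\in[-2n,-n)$ and $b\in[n,2n)$ are independent and uniformly
distributed. Let $\cI_n(\omega,\omega')$ be the mutual information between $I$
and the outcomes in $[-3n,3n]$ in the state $\omega'_I\otimes\omega_{I^c}$.

\begin{lemma}\label{L-2.1}
Let $(\omega,\omega')$ be one of the following:
\begin{itemize}
\item[(a)] a fixed pair of distinct ergodic states;
\item[(b)] a random pair of factor states which has a shift-invariant law and
satisfies $\omega\ne\omega'$ with positive probability.
\end{itemize}
Then, after conditioning in case {\rm(b)} on a suitable event of positive
probability, both $\bE\,\cI_n(\omega,\omega')$ and $\bE\,\cI_n(\omega',\omega)$
are at least $(2-o(1))\log n$.
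\end{lemma}

\begin{proof}
Given the pair, let $\zeta$ and $\zeta'$ be independent with laws $\mu_\omega$
and $\mu_{\omega'}$. Then $(\omega,\omega',\zeta,\zeta')$ is stationary. By
\eqref{F-2.1} there is an indicator function $g$ of the coordinates
$0,\dots,L$ such that $\mu_{\omega'}(g)\ne\mu_\omega(g)$ with positive
probability. Let $g_x$ be its translates, and put
$$
c_x:=\mu_{\omega'}(g_x)-\mu_\omega(g_x),\qquad
s_x:=c_x\Bigl(g_x-\frac{\mu_\omega(g_x)+\mu_{\omega'}(g_x)}2\Bigr).
$$
Thus $|s_x|\le1$, $\mu_\omega(s_x)=-c_x^2/2$ and $\mu_{\omega'}(s_x)=c_x^2/2$.
By Birkhoff's theorem the averages of $c_x^2/2$ converge to a limit $v$, and
the invariant event $\{v>0\}$ has positive probability. We condition on it.
This preserves stationarity, and the event is symmetric in $\omega$ and
$\omega'$.

Again by Birkhoff's theorem, the averages of $s_x(\zeta)$ over $(0,m]$ and over
$(-m,0]$ converge almost surely to a common limit. Given the pair, this limit
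is uncorrelated with every local function $h$ of $\zeta$. Indeed, in case (a)
the $c_x$ are constant and the covariances of $h$ and $g_x$ tend to $0$ in
Ces\`aro mean. In case (b) these covariances tend to $0$ by the cluster
property of factor states \cite[2.6.10]{BR}. Hence the limit equals its
conditional mean $-v$. In the same way, the averages of $s_x(\zeta')$ converge
to $v$.

Let $n\ge L$, let $I=(a,b]$ be an independent droplet of size $n$, and let
$\zeta^I$ be equal to $\zeta'$ on $I$ and to $\zeta$ elsewhere. This is the
sequence of outcomes in the state $\omega'_I\otimes\omega_{I^c}$. Choose
$\hat a\in[-2n,-n)$ and $\hat b\in[n,2n)$ so as to maximize
$\sum_{\hat a<x\le\hat b}s_x(\zeta^I)$. Only the pair and the outcomes in
$[-3n,3n]$ are needed for this. For $m>0$,
\begin{align*}
\hat b=b+m\ &\Longrightarrow\ \sum_{b<x\le b+m}s_x(\zeta)\ge0,&
\hat b=b-m\ &\Longrightarrow\ \sum_{b-m<x\le b}s_x(\zeta')\le2L,\\
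\hat a=a-m\ &\Longrightarrow\ \sum_{a-m<x\le a}s_x(\zeta)\ge-2L,&
\hat a=a+m\ &\Longrightarrow\ \sum_{a<x\le a+m}s_x(\zeta')\le0.
\end{align*}
By stationarity and the almost sure convergence above, the probability that one
of these four inequalities holds for some $m>K$ is at most a number $\eps_K$
which does not depend on $n$ and tends to $0$ as $K\to\infty$. Therefore the
conditional entropy of $I$ given $(\hat a,\hat b)$ is at most
$\log2+2\log(2K+1)+2\eps_K\log n$. The entropy of $I$ is $2\log n$, so the
first bound follows. The second follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-1.1}]
Fix $n$, and let $N>6n$ and $V:=[1,(k+1)N]$. Take $k$ independent droplets of
size $n$, and let $I_j$ be the $j$th one translated by $jN$. Consider the state
$$
\omega_{V\setminus\bigcup_jI_j}\otimes\omega'_{I_1}\otimes\cdots\otimes
\omega'_{I_k}
$$
of $\cF_V$, and let $\psi$ be its average over the droplets.

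By Holevo's bound, $S(\psi)$ exceeds the average entropy of these states by at
least the mutual information between $(I_1,\dots,I_k)$ and the outcomes in $V$.
Since the $I_j$ are independent, this information is at least
$k\,\cI_n(\omega,\omega')$. By the subadditivity of entropy we obtain
$$
S(\psi)\ge S(\omega_V)+k\,\cI_n(\omega,\omega')
+k\,\bE\bigl[S(\omega'_I)-S(\omega_I)\bigr],
$$
where $I$ is a droplet of size $n$.

A set $X$ which meets $I_j$ and also meets $V^c$ or another droplet has
diameter at least $N-6n$. For each $j$ the norms of the corresponding terms sum
to at most
$$
\eps_N:=4n\sum_{X\ni0,\ \diam X\ge N-6n}\|\Phi(X)\|.
$$
Every other term is affected by at most one droplet. Hence
$$
\psi(H_V)\le\omega(H_V)+k\,\bE\bigl[(\omega'-\omega)(H_I)
+(\omega'_I\otimes\omega_{I^c}-\omega)(W_I)\bigr]+4k\eps_N.
$$

On the other hand, since $\omega$ is an equilibrium state,
$$
S(\psi)-\psi(H_V)\le\log\Tr e^{-H_V}=S(\omega_V)-\omega(H_V)+o(k).
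$$
Dividing by $k$ and letting $k\to\infty$ and then $N\to\infty$, we get
$$
\cI_n(\omega,\omega')\le\bE\bigl[S(\omega_I)-S(\omega'_I)
+(\omega'-\omega)(H_I)+(\omega'_I\otimes\omega_{I^c}-\omega)(W_I)\bigr].
$$
Add the same inequality with $\omega$ and $\omega'$ interchanged. The entropies
and the local Hamiltonians cancel, and Lemma \ref{L-2.1} gives
$$
(4-o(1))\log n\le\bE\,E_I(\omega,\omega')
\le\max_{2n\le m\le4n}E_m(\omega,\omega').
$$
This is the first assertion. The second follows from \eqref{F-1.1}, because an
interaction with several equilibrium states has two ergodic ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-1.2}, {\rm(iv) $\Rightarrow$ (ii)}]
Take any equilibrium state. By (K1) and (K2) it is the barycenter of a unique
measure $\nu$ on the extremal KMS states, and $\nu$ is shift-invariant by
uniqueness. Suppose that $\nu$ is not a point mass. Then a pair with law
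$\nu\times\nu$ satisfies (b) of Lemma \ref{L-2.1}.

The mutual information between $I$ and the outcomes is at most the average
relative entropy of their conditional laws with respect to any fixed law. By
the monotonicity of relative entropy, $\cI_n(\omega,\omega')$ is therefore at
most the average over $I$ of $S(\omega'_I\otimes\omega_{I^c},\omega)$.
Translates of KMS states are KMS states, so \eqref{F-1.3} and Lemma \ref{L-2.1}
give
$$
(4-o(1))\log n\le\max_{2n\le m\le4n}E_m(\Phi),
$$
contradicting (iv). Thus every equilibrium state is an extremal KMS state.
Since the equilibrium states form a convex set, there is only one, and it is a
factor state.
\end{proof}

\section{Macroscopic uniformity}

In this section and the next we assume that $\Phi\in\cL_\lambda$ satisfies (ii)
of Theorem \ref{T-1.2}, and we denote its equilibrium state by $\bar\omega$.
Put $M:=\|\Phi\|_\lambda+1$ and $\vartheta:=\lambda/(16M)$.

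Let $\|\Phi'-\Phi\|_\lambda\le1$, and let $\chi$ be the product of two KMS
states of $\Phi'$. With $\alpha$ and $Q_I$ formed from $\Phi'$, define
$$
b_s:=\alpha_{-is}(u_I),\qquad
R_I(s):=\chi^{b_s}\bigl(\alpha_{-is}(Q_I)\bigr),\qquad0\le s\le\vartheta.
$$
By \eqref{F-1.2}, $R_I(0)$ is the exchange energy. The norm estimate for
$R_I(s)$ is of order $\log|I|$, possibly with a large constant. We shall
improve it as follows.

\begin{prop}\label{P-3.1}
For every $\eps>0$ there are $\eta>0$ and $n_0$ such that
$|R_I(s)|\le\eps\log|I|$ whenever $\|\Phi'-\Phi\|_\lambda\le\eta$ and
$|I|\ge n_0$, for all $\chi$ as above and all $s\in[0,\vartheta]$.
\end{prop}

The reason is that the long-range part of $Q_I$ consists of spatial averages,
and these take nearly the same values in all states of small relative entropy.
To show this we need two lemmas.

\begin{lemma}\label{L-3.2}
For every $p\ge1$, the chain $\cF^{\otimes p}$ consisting of $p$ uncoupled
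copies has the unique equilibrium state $\bar\omega^{\otimes p}$. In
particular, the doubled chain satisfies {\rm(ii)}.
\end{lemma}

\begin{proof}
An equilibrium state $\chi$ of $\cF^{\otimes p}$ is a KMS state by (K2). Its
restriction to each copy is an invariant KMS state, hence equals $\bar\omega$.
In the GNS representation of $\chi$, let $\cN$ be the von Neumann algebra
generated by the first copy. The cyclic vector is separating, so $\cN$ is
isomorphic to the GNS algebra of $\bar\omega$ and is a factor. It is invariant
under the modular group. By Takesaki's theorem \cite{Ta} there is a
$\chi$-preserving conditional expectation onto $\cN$. It maps every element
commuting with $\cN$ into the center of $\cN$, that is, to a scalar. Hence
$\chi$ is the product of $\bar\omega$ and its restriction to the other copies.
The same holds for each copy.
\end{proof}

\begin{lemma}\label{L-3.3}
For every $\eps>0$ there is $\eta>0$ with the following properties, for all
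finite $X\subset\bZ$.

$(1)$ Let $\omega$ be a KMS state of an interaction $\Phi'$ with
$\|\Phi'-\Phi\|_\lambda\le\eta$. If a state $\psi$ and a finite interval $J$
satisfy $1+S(\psi,\omega)\le\eta|J|$, then
$$
\biggl|\frac1{|J|}\sum_{x\in J}\psi(\theta^x(a))-\bar\omega(a)\biggr|
\le\eps e^{\lambda|X|/2}\|a\|,\qquad a\in\cF_X.
$$

$(2)$ If $Y\subset X$ and $\dist(Y,X\setminus Y)\ge1/\eta$, then
$\|\bar\omega_X-\bar\omega_Y\otimes\bar\omega_{X\setminus Y}\|
\le\eps e^{\lambda|X|/2}$.
\end{lemma}

\begin{proof}
Suppose that (1) fails along a sequence with $\eta\to0$ and $\|a\|=1$. Then
$|J|\to\infty$, and $|X|$ is bounded because the left side is at most $2$.
Passing to a subsequence, we may assume that
$$
X=(X_1+y_1)\cup\dots\cup(X_p+y_p),
$$
where $X_1,\dots,X_p$ are fixed and $|y_i-y_j|\to\infty$ for $i\ne j$. We may
also assume that the limits
$$
\chi(a_1\otimes\cdots\otimes a_p):=\lim\frac1{|J|}\sum_{x\in J}
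\psi\bigl(\theta^{x+y_1}(a_1)\cdots\theta^{x+y_p}(a_p)\bigr)
$$
exist for all local $a_1,\dots,a_p$. They define an invariant state $\chi$ of
$\cF^{\otimes p}$. We claim that it is an equilibrium state.

Fix $L$ and put $B_x:=\bigcup_j([1,L]+x+y_j)$, which is eventually a disjoint
union. Each $B_x$ meets fewer than $2p^2L$ of the other sets $B_{x'}$. So $J$
can be divided into $2p^2L$ classes in each of which the sets $B_x$ are
disjoint. Let $\rho'_L$ be the Gibbs state of $\Phi'$ on $[1,L]$, and let
$w'_L$ be the sum of $\|\Phi'(Z)\|$ over the sets $Z$ crossing $[1,L]$. For one
class $D$, let $V$ be the sum of all terms of $\Phi'$ which cross one of the
$p|D|$ intervals making up $\bigcup_{x\in D}B_x$. By (K3), the restriction of
$[\omega^{-V}]$ to this union is a product of copies of $\rho'_L$.
Superadditivity, monotonicity and (K3) give
$$
\sum_{x\in D}S\bigl(\psi_{B_x},(\rho'_L)^{\otimes p}\bigr)
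\le S(\psi,[\omega^{-V}])\le S(\psi,\omega)+2p|D|w'_L.
$$
Sum over the classes, divide by $|J|$ and use the convexity of relative
entropy. In the limit we obtain $S(\chi_L,\rho_L^{\otimes p})\le2pw_L$, where
$\rho_L$ and $w_L$ refer to $\Phi$. Since $w_L=o(L)$, this says that $\chi$
satisfies the variational principle.

By Lemma \ref{L-3.2}, $\chi=\bar\omega^{\otimes p}$. The same argument applies
with $\Phi'=\Phi$ and $\psi=\omega=\bar\omega$. Thus, on the finite-dimensional
algebra $\cF_X\cong\bigotimes_j\cF_{X_j}$, both the average of the states
$\psi\circ\theta^x$ and the state $\bar\omega$ converge to
$\bigotimes_j\bar\omega_{X_j}$. This contradiction proves (1).

If (2) fails along a sequence, decompose $X$ in the same way. Eventually each
$X_j+y_j$ lies in $Y$ or in $X\setminus Y$. The convergence of $\bar\omega_X$
to $\bigotimes_j\bar\omega_{X_j}$ is again a contradiction.
\end{proof}

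\begin{proof}[Proof of Proposition \ref{P-3.1}]
Let $n:=|I|$, and let $\Psi$ be the doubled interaction of $\Phi'$. We first
write $Q_I$ as a sum of spatial averages. Fix $X$ with $\min X=0$. As $x$ runs
through $\bZ$, the set $Y:=\{y\in X:x+y\in I\}$ changes at most $2|X|$ times.
Let $J$ range over the maximal intervals of $x$ on which $Y$ is constant and
different from $\emptyset$ and $X$. Then
$$
Q_I=\sum_{(X,J)}\sum_{x\in J}\theta^x(q_{X,J}),\qquad
q_{X,J}:=\Psi(X)-u_Y\Psi(X)u_Y,
$$
and $\|q_{X,J}\|\le4\|\Phi'(X)\|$. For $y\in Y$ and $y'\in X\setminus Y$ we
have $J+y\subset I$ and $J+y'\subset I^c$. Hence
$$
|J|\le n,\qquad|J|\le\dist(Y,X\setminus Y)\le\diam X.
$$
Each $X$ has $|X|$ translates containing $0$, so for every integer $\ell\ge1$
\begin{equation}\label{F-3.1}
\sum_{(X,J):\,|J|\le\ell}|J|\,e^{\lambda|X|}\|\Phi'(X)\|\le2M(1+\log\ell).
\end{equation}

By Lemma \ref{L-1.4} and \eqref{F-3.1} with $\ell=n$, we have
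$\|\alpha_{-is}(Q_I)\|\le16M(1+\log n)$. Analytic continuation of \eqref{F-1.2}
gives
\begin{equation}\label{F-3.2}
\frac{d}{ds}b_s=-i\delta(b_s)=\alpha_{-is}(Q_I)\,b_s,
\quad\mbox{hence}\quad\|b_s\|\le(en)^\lambda.
\end{equation}
Since $b_s^2=\1$, we also have $\chi(b_s^*b_s)\ge\|b_s\|^{-2}$. Lemma
\ref{L-1.5} now yields
\begin{equation}\label{F-3.3}
S(\chi^{b_s},\chi)\le(16M+4\lambda)(1+\log n).
\end{equation}

Put $\ell:=\lceil(\log n)^2\rceil$ and $\bar\chi:=\bar\omega\otimes\bar\omega$.
Consider a pair $(X,J)$ with $|J|>\ell$, and write $q:=q_{X,J}$. Let $n$ be
large and $\Phi'$ close to $\Phi$. By Lemma \ref{L-3.2} and \eqref{F-3.3},
Lemma \ref{L-3.3}\,(1) applies on the doubled chain to both $\psi=\chi^{b_s}$
and $\psi=\chi$. Using it for each term of the decomposition in Lemma
\ref{L-1.4}, we get
$$
\biggl|\frac1{|J|}\sum_{x\in J}(\chi^{b_s}-\chi)
\bigl(\theta^x\alpha_{-is}(q)\bigr)\biggr|\le4\eps e^{\lambda|X|}\|q\|.
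$$
Since $\chi$ is $\alpha$-invariant,
$\chi(\theta^x\alpha_{-is}(q))=\chi(\theta^x(q))$. The average of these numbers
over $J$ differs from $\bar\chi(q)$ by at most $\eps e^{\lambda|X|}\|q\|$.
Finally, Lemma \ref{L-3.3}\,(2) gives
$$
|\bar\chi(q)|=2\bigl|(\bar\omega_X-\bar\omega_Y\otimes
\bar\omega_{X\setminus Y})(\Phi'(X))\bigr|
\le2\eps e^{\lambda|X|}\|\Phi'(X)\|.
$$
So the pair $(X,J)$ contributes at most $22\eps|J|e^{\lambda|X|}\|\Phi'(X)\|$
to $|R_I(s)|$. For the pairs with $|J|\le\ell$ we use the norm estimate of
Lemma \ref{L-1.4}. By \eqref{F-3.1},
$$
|R_I(s)|\le16M(1+\log\ell)+44\eps M(1+\log n).
$$
Since $\log\ell=o(\log n)$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Boundedness of the exchange energy}

We now complete the proof of Theorem \ref{T-1.2}. Let $\omega,\omega'$ be KMS
states of $\Phi$ and $\chi:=\omega\otimes\omega'$. No constant below depends on
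these states. We first show that an event of very small probability remains
unlikely after an exchange.

\begin{lemma}\label{L-4.1}
Let $\kappa:=\vartheta/(2+2\vartheta)$. For every $\eps>0$ there is $C_\eps$
such that
$$
\chi(u_Ieu_I)\le C_\eps|I|^\eps\chi(e)^\kappa
$$
for all finite intervals $I$ and all $e\in\cF\otimes\cF$ with $0\le e\le\1$.
\end{lemma}

\begin{proof}
By \eqref{F-3.2}, the derivative of $\log\chi(b_s^*b_s)$ is
$2\operatorname{Re}R_I(s)$. Proposition \ref{P-3.1} for long intervals and
\eqref{F-3.2} for short ones give
$\chi(b_\vartheta^*b_\vartheta)^{1/2}\le C_\eps|I|^\eps$ with $C_\eps\ge1$.

The function $F(t):=\chi(u_Ie\,\alpha_t(u_I))$ has a bounded analytic extension
to the strip $-\vartheta\le\operatorname{Im}z\le1$. This follows from Lemma
\ref{L-1.4} near and below the real axis, and from the KMS condition above it.
By the Schwarz inequality and the invariance of $\chi$,
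$$
|F(t-i\vartheta)|\le\chi(b_\vartheta^*b_\vartheta)^{1/2},\qquad
|F(t+i)|=|\chi(\alpha_t(u_I)u_Ie)|\le\chi(e)^{1/2}.
$$
The three lines theorem gives the stated bound for $F(0)$.
\end{proof}

The next lemma is a quantitative substitute for the ergodic theorem in Lemma
\ref{L-2.1}. It says that a reversal of sign can be located with polynomial
accuracy, even in a sequence whose mean is polynomially small. For an interval
$J$, a function $f\in\bR^J$ and $t\in J$, let $f^t(x):=-f(x)$ for $x\le t$ and
$f^t(x):=f(x)$ for $x>t$. We write $r_+:=\max\{r,0\}$.

\begin{lemma}\label{L-4.2}
Let $|J|=3^m$. There are functions $e_t:\bR^J\to[0,1]$, $t\in J$, such that
for all $f\in[-1,1]^J$
$$
\frac1{|J|}\sum_{t\in J}e_t(f)\le\Bigl(\frac89\Bigr)^m,\qquad
\frac1{|J|}\sum_{t\in J}e_t(f^t)\ge
\biggl(\frac1{|J|}\sum_{x\in J}f(x)\biggr)_+^2.
$$
\end{lemma}

\begin{proof}
Divide $J$ repeatedly into three equal parts. This gives a ternary tree of
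intervals. Let $a_v$ be the mean of $f$ over the node $v$, and let
$v_1,v_2,v_3$ be the children of an inner node $v$ from left to right. Call
$v_j$ {\it admissible} for $f$ if $a_{v_i}<0$ for all $i<j$ and $a_{v_i}>0$ for
all $i>j$. Define $e_t(f):=(2/3)^k$, where $k$ is the number of nodes other
than the root which contain $t$ and are not admissible for $f$.

The children $v_1$ and $v_3$ cannot both be admissible, since they require
opposite signs of $a_{v_2}$. So at every node the three factors have mean at
most $(1+1+2/3)/3=8/9$. This proves the first inequality.

Call an inner node $v$ {\it good} if $a_{v_1},a_{v_2},a_{v_3}$ are all
positive. If $v$ is good and $t\in v_j$, then $v_j$ is admissible for $f^t$.
Let $k_v(t)$ be the number of inner nodes $w$ with $t\in w\subset v$ which are
not good, and let $G_v$ be the mean of $(2/3)^{k_v(t)}$ over $t\in v$. The left
side of the second inequality is at least $G_J$. We show by induction that
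$G_v\ge(a_v)_+^2$. For a leaf, $G_v=1$. If $v$ is good, then
$$
G_v=\frac13\sum_jG_{v_j}\ge\frac13\sum_ja_{v_j}^2\ge a_v^2.
$$
If $v$ is not good, then at most two of the numbers $(a_{v_j})_+$ are nonzero,
and their sum is at least $3(a_v)_+$. Hence
\[
G_v=\frac29\sum_jG_{v_j}\ge\frac29\cdot\frac12
\Bigl(\sum_j(a_{v_j})_+\Bigr)^2\ge(a_v)_+^2.\qedhere
\]
\end{proof}

Let $\zeta,\zeta'$ be independent with laws $\mu_\omega,\mu_{\omega'}$. For a
finite interval $I$ and $x\in I$, let $\cO_x^I$ be the set of real functions
$f(\zeta,\zeta')$ of finitely many coordinates such that
\begin{itemize}
\item $|f|\le1$;
\item $f$ changes sign when $\zeta_x$ and $\zeta'_x$ are interchanged;
\item $f$ is unchanged when $\zeta_y$ and $\zeta'_y$ are interchanged, for each
$y\in I\setminus\{x\}$.
\end{itemize}
Nothing is required at the sites outside $I$. Put
$D_x^I:=\sup\{\bE f:f\in\cO_x^I\}$, a number in $[0,1]$.

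\begin{lemma}\label{L-4.3}
There are $c,C>0$ such that for all finite intervals $J\subset I$ with
$|J|=3^m$,
$$
\frac1{|J|}\sum_{x\in J}D_x^I\le C|J|^{-c}.
$$
\end{lemma}

\begin{proof}
Choose $f_x\in\cO_x^I$ for each $x\in J$, and regard $f=(f_x)_{x\in J}$ as a
random element of $[-1,1]^J$. Interchanging $\zeta$ and $\zeta'$ on
$J_t:=\{x\in J:x\le t\}$ turns $f$ into $f^t$. Let $X\supset J$ be a finite set
containing all sites on which $f$ depends, and put
$$
\hat e_t:=\sum_{\zeta_X,\zeta'_X}e_t\bigl(f(\zeta,\zeta')\bigr)
\bigotimes_{x\in X}\bigl(p_{\zeta_x}\otimes p_{\zeta'_x}\bigr).
$$
Then $0\le\hat e_t\le\1$, $\chi(\hat e_t)=\bE\,e_t(f)$ and
$\chi(u_{J_t}\hat e_tu_{J_t})=\bE\,e_t(f^t)$. Lemmas \ref{L-4.2} and
\ref{L-4.1}, together with Jensen's inequality, give
\begin{align*}
\biggl(\frac1{|J|}\sum_{x\in J}\bE f_x\biggr)_+^2
&\le\frac1{|J|}\sum_{t\in J}\chi(u_{J_t}\hat e_tu_{J_t})\\
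&\le C_\eps|J|^\eps\biggl(\frac1{|J|}\sum_{t\in J}\chi(\hat e_t)\biggr)^\kappa
\le C_\eps3^{m\eps}\Bigl(\frac89\Bigr)^{m\kappa}.
\end{align*}
Choose $\eps$ with $3^\eps(8/9)^\kappa<1$ and take the supremum over the $f_x$.
\end{proof}

Although $D_x^I$ concerns an interchange at one site only, these numbers
control all many-body terms.

\begin{lemma}\label{L-4.4}
Let $\gamma:=\min\{1,\lambda/(2\log C_0)\}$. For every finite $X$,
$$
\bigl\|(\omega-\omega'_I\otimes\omega_{I^c})_X\bigr\|
\le2e^{\lambda|X|}\sum_{x\in X\cap I}(D_x^I)^\gamma,
$$
and the same holds with $\omega$ and $\omega'$ interchanged.
\end{lemma}

\begin{proof}
Write $\mu:=\mu_\omega$, $\mu':=\mu_{\omega'}$ and $Z:=X\setminus I$. For
$Y\subset X\cap I$ let $T(Y)$ be the $\ell^1$ distance between the marginals
$\mu|_{Z\cup Y}$ and $\mu|_Z\times\mu'|_Y$. Thus $T(\emptyset)=0$. Let
$x\in(X\cap I)\setminus Y$, and let $z,y,s$ denote outcomes on $Z$, $Y$ and
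$\{x\}$. By the triangle inequality and \eqref{F-2.1},
\begin{align*}
T(Y\cup\{x\})-T(Y)
&\le\sum_{z,y,s}\mu(z,y)\,\bigl|\mu(s\,|\,z,y)-\mu'(s\,|\,y)\bigr|\\
&\le C_0^{|X|}\sum_{z,y,s}\bigl|\mu(z,y,s)\mu'(y)-\mu(z,y)\mu'(y,s)\bigr|.
\end{align*}
Let $h(z,y,s)$ be the sign of the last difference. The last sum is the
expectation of
$$
1_{\{\zeta_Y=\zeta'_Y\}}
\bigl(h(\zeta_Z,\zeta_Y,\zeta_x)-h(\zeta_Z,\zeta_Y,\zeta'_x)\bigr).
$$
One half of this function belongs to $\cO_x^I$, so the sum is at most $2D_x^I$.
Adding the sites of $X\cap I$ one at a time and using \eqref{F-2.1} again, we
bound the norm in the lemma by $2\min\{1,r\}$, where
$r:=C_0^{2|X|}\sum_{x\in X\cap I}D_x^I$. The assertion follows from
$\min\{1,r\}\le r^\gamma$. The last statement holds because $\cO_x^I$ is
invariant under interchanging the two arguments of $f$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T-1.2}]
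(ii) $\Rightarrow$ (iii). By Lemma \ref{L-4.4},
$$
E_I(\omega,\omega')\le4\sum_{x\in I}(D_x^I)^\gamma
\sum_{X\ni x,\ X\not\subset I}e^{\lambda|X|}\|\Phi(X)\|.
$$
Consider the sites $x\in I$ with $3^m\le\dist(x,I^c)<3^{m+1}$. For such a site
every $X$ in the inner sum has diameter at least $3^m$, so that sum is at most
$M(1+m\log3)3^{-m}$. If there are such sites, they are covered by four
subintervals of $I$ of length $3^m$. By Lemma \ref{L-4.3} and the concavity of
$r^\gamma$,
$$
E_I(\omega,\omega')\le16M\sum_{m\ge0}(1+m\log3)\,(C3^{-mc})^\gamma<\infty,
$$
uniformly in $I$, $\omega$ and $\omega'$.

(iii) $\Rightarrow$ (i). Let $\omega,\omega'$ be extremal KMS states. By
\eqref{F-1.3} and monotonicity, $S(\omega'_I,\omega_I)$ is bounded in $I$.
Hence $S(\omega',\omega)<\infty$, and the two states are not disjoint. By (K1)
they are equal.

(i) $\Rightarrow$ (ii) follows from (K1) and (K2), (iii) $\Rightarrow$ (iv) is
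trivial, and (iv) $\Rightarrow$ (ii) was proved in Section 2.

If $\Phi$ satisfies (ii), then Proposition \ref{P-3.1} with $s=0$ and $\eps=1$
shows that every $\Phi'$ near $\Phi$ satisfies (iv). This proves openness.
Finally, $\tau(\Phi)<1$ implies (iv) by \eqref{F-1.1}.
\end{proof}

The proof also shows that a unique KMS state obeys an area law, although its
surface energy may be unbounded.

\begin{cor}\label{C-4.5}
Suppose that $\Phi\in\cL_\lambda$ has a unique KMS state $\omega$. Then
$S(\omega_n)-ns(\omega)$ is bounded. Moreover, there is $c>0$ such that
$\omega(a\theta^r(b))-\omega(a)\omega(b)=O(r^{-c})$ for all local $a,b$.
\end{cor}

\begin{proof}
Take $\omega'=\omega$ and put $E:=\sup_nE_n(\Phi)$. Since $u_I^2=\1$,
monotonicity and \eqref{F-1.3} give
$$
S(\omega,\omega_I\otimes\omega_{I^c})\le S(\chi,\chi^{u_I})
=S(\chi^{u_I},\chi)\le E.
$$
In particular $2S(\omega_n)-S(\omega_{2n})\le E$. Iterating this gives
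$0\le S(\omega_n)-ns(\omega)\le E$.

Next, $D_x^I$ decreases as $I$ increases, and it is now unchanged when $x$ and
$I$ are translated together. Hence $D_0^{[-n,n]}\le D_x^{[1,n]}$ for all
$x\in[1,n]$, and Lemma \ref{L-4.3} shows that $D_0^{[-n,n]}$ decays like a
power of $n$. Apply Lemma \ref{L-4.4} with $I=[-r/2,r/2]$.
\end{proof}

\section{Inverse square interactions and gauge-invariant systems}

When the interaction has an exact inverse square tail, the exchange energy can
be computed, and Theorem \ref{T-1.1} becomes a lower bound on the distance
between two phases. Recall that $\omega_1$ is the restriction of $\omega$ to
one site.

\begin{thm}\label{T-5.1}
Let $\Phi=\Phi_1+\Phi_2$, where $\tau(\Phi_1)=0$ and $\Phi_2$ is a pair
interaction with $r^2\Phi_2(\{0,r\})\to-K$ in $M_d(\bC)\otimes M_d(\bC)$ as
$r\to\infty$. Then any two distinct ergodic equilibrium states satisfy
\begin{equation}\label{F-5.1}
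\bigl((\omega_1-\omega'_1)\otimes(\omega_1-\omega'_1)\bigr)(K)\ge2.
\end{equation}
In particular, there are only finitely many ergodic equilibrium states.
\end{thm}

\begin{proof}
Let $K_r$ be the element $K$ placed on the sites $0$ and $r$. There are
$2\min\{r,n\}$ pairs at distance $r$ which cross $[1,n]$. Hence, up to an error
$o(\log n)$, the exchange energy $E_n(\omega,\omega')$ equals
$$
\sum_{r=1}^n\frac2r\Bigl(\omega(K_r)+\omega'(K_r)
-(\omega_1\otimes\omega'_1+\omega'_1\otimes\omega_1)(K)\Bigr).
$$
By ergodicity, $\omega(K_r)\to(\omega_1\otimes\omega_1)(K)$ in Ces\`aro mean,
hence also in logarithmic mean, and likewise for $\omega'$. So
$E_n(\omega,\omega')/\log n$ converges to twice the left side of
\eqref{F-5.1}, and Theorem \ref{T-1.1} applies. The last assertion follows from
the compactness of the state space of $M_d(\bC)$.
\end{proof}

For example, let $d=2$ and $K=\beta J\sigma^3\otimes\sigma^3$, and let $\Phi$
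be invariant under the flip $\bigotimes\Ad\sigma^1$. Transverse fields and
finite range exchange terms of any strength and sign are allowed. Let $m$ be
the largest value of $\omega(\sigma^3_0)$ over the equilibrium states. It is
attained at an ergodic state. Comparing this state with its flip, we find that
$$
m=0\quad\mbox{or}\quad2\beta Jm^2\ge1.
$$
For the classical ferromagnet this is the inequality of \cite{ACCN}. By Remark
\ref{R-1.3} the constant in \eqref{F-5.1} is optimal.

We turn to the setting of \cite{AHP}. Let $U$ be a continuous unitary
representation of a separable compact group $G$ on $\bC^d$, and let $\cA$ be
the subalgebra of $\cF$ fixed by all $\bigotimes_\bZ\Ad U_g$. Let $\Phi$ be an
interaction with values in $\cA$. A {\it chemical potential} is a continuous
one-parameter subgroup $\xi$ of $G$. Choose a selfadjoint $h$ with
$\Ad U_{\xi_t}=\Ad e^{ith}$ and $\Tr e^{-h}=1$, and let $\Phi^h$ be obtained
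from $\Phi$ by adding $h$ at every site. The product state with density
$e^{-h}$ restricts to a faithful extremal tracial state $\phi$ of $\cA$, and
every such trace arises in this way \cite[Proposition 1.3]{AHP}.

For a $\theta$-invariant state $\omega$ of $\cA$, let
$\SM(\omega,\phi):=\lim_n\frac1nS(\omega_n,\phi_n)$, the restrictions being to
$\cA\cap\cF_n$. This limit is a supremum. By \cite[Proposition 1.4]{AHP},
\begin{equation}\label{F-5.2}
p(\Phi,\phi):=\lim_{n\to\infty}\frac1n\log\phi(e^{-H_n})
=\sup_\omega\bigl\{-\SM(\omega,\phi)-\omega(A_\Phi)\bigr\}.
\end{equation}
A state $\omega$ of $\cA$ satisfies the {\it weak Gibbs condition} if, for
every finite $\Lambda$, the state $[\omega^{-W_\Lambda}]$ agrees on
$\cA\cap\cF_\Lambda$ with
$\phi^G_\Lambda:=\phi(e^{-H_\Lambda}\,\cdot)/\phi(e^{-H_\Lambda})$. For bounded
surface energies the following equivalence is part of \cite[Theorem 1.5]{AHP}.

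\begin{thm}\label{T-5.2}
If $\tau(\Phi)<1$, then exactly one state attains the supremum in
\eqref{F-5.2}. If in addition $\Phi\in\cL_\lambda$, then the following
conditions on a state $\omega$ of $\cA$ are equivalent:
\begin{itemize}
\item[(i)] $\omega$ is a KMS state with chemical potential $\xi$, that is, it
extends to a KMS state of $\Phi^h$ on $\cF$;
\item[(ii)] $\omega$ is $\theta$-invariant and satisfies the weak Gibbs
condition;
\item[(iii)] $\omega$ is $\theta$-invariant and attains the supremum in
\eqref{F-5.2}.
\end{itemize}
\end{thm}

\begin{proof}
We follow the tangent functional argument of \cite{AHP}. The interactions
$\Phi^h$ and $\Phi$ have the same surface energies, so $\Phi^h$ has a unique
equilibrium state $\hat\omega$ by Theorem \ref{T-1.1}. Let $\Phi'$ be a finite
range interaction with values in $\cA$. Elements of $\cA\cap\cF_n$ commute with
$\bigotimes_1^ne^{-h}$, so $p(\Phi+t\Phi',\phi)=P(\Phi^h+t\Phi')$. By the
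uniqueness of $\hat\omega$, this function of $t$ is differentiable at $0$ with
derivative $-\hat\omega(A_{\Phi'})$ \cite{Is}.

The supremum in \eqref{F-5.2} is attained because $\SM(\cdot,\phi)$ is lower
semicontinuous. If $\omega$ attains it, then
$p(\Phi+t\Phi',\phi)\ge p(\Phi,\phi)-t\omega(A_{\Phi'})$ for all $t$, whence
$\omega(A_{\Phi'})=\hat\omega(A_{\Phi'})$. Taking for $\Phi'$ the translates of
one local selfadjoint element of $\cA$, we get $\omega=\hat\omega|_\cA$.

If $\Phi\in\cL_\lambda$, then $\hat\omega$ is the only KMS state of $\Phi^h$ by
Theorem \ref{T-1.2}. So (i) and (iii) both say that $\omega=\hat\omega|_\cA$.
The algebra $\cA$ contains $W_\Lambda$ and is invariant under the dynamics of
$\Phi^h$. For $\omega=\hat\omega|_\cA$ the perturbation series \cite[5.4.4]{BR}
therefore gives $[\omega^{-W_\Lambda}]=[\hat\omega^{-W_\Lambda}]|_\cA$, and
(ii) follows from (K3). Conversely, (ii) and \cite[(1.3)]{AHP} give
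$$
S(\omega_n,\phi_n)+\omega(H_n)+\log\phi(e^{-H_n})
=S(\omega_n,\phi^G_n)\le2\|W_n\|,
$$
and dividing by $n$ yields (iii).
\end{proof}

\section{Remarks and problems}

\noindent
{\bf 6.1.}\enspace
The openness in Theorem \ref{T-1.2} does not extend to any slower power law.
For the Ising ferromagnet with coupling $r^{-a}$, $1<a<2$, the spontaneous
magnetization vanishes at the critical point \cite{ADS}. So the Gibbs state is
unique at $\beta_c$, while phases coexist for all $\beta>\beta_c$.

\medskip\noindent
{\bf 6.2.}\enspace
Our results leave open the value $\tau(\Phi)=1$. For the Ising interaction of
Remark \ref{R-1.3}, uniqueness still holds at this value by \eqref{F-5.1},
because $m<1$. We do not know whether this is a general fact.

\medskip\noindent
{\bf 6.3.}\enspace
Theorem \ref{T-1.1} uses only the operator norm of $W_n$. Theorem \ref{T-1.2}
needs $\Phi\in\cL_\lambda$, and this space does not contain every interaction
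with bounded surface energy. Does $\tau(\Phi)<1$ exclude non-invariant KMS
states for every interaction which generates a dynamics?

\medskip\noindent
{\bf 6.4.}\enspace
The exponent obtained in Corollary \ref{C-4.5} is small. For pair interactions
of order $r^{-2}$ we expect correlations of order $r^{-2}$ whenever the KMS
state is unique. We also expect the pressure to be analytic on the open set of
Theorem \ref{T-1.2}. Neither statement is proved here.

\end{document}
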